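\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs,hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\un}{N_{s\cup 0}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand*\dd{\mathop{}\!\mathrm{d}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[More than 98.6\% of the zeros are simple or on the critical line]
{More than 98.6\% of the zeros of the Riemann zeta function are simple or on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M06, 11M26}
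\thanks{Key words and phrases: Riemann zeta function, critical line, multiple zeros, mollifiers, large sieve}

\begin{abstract}
We show, without any hypothesis, that the multiple zeros of the Riemann zeta function off the critical line make up asymptotically less than $1.4\%$ of the nontrivial zeros, counted with multiplicity. The proportion stays below $1.44\%$ when the critical zeros of multiplicity at least four are added.
\end{abstract}
\maketitle

\section{Introduction}
The hypothesis formulated by Riemann in 1859 places every nontrivial zero $\rho=\beta+i\gamma$ of $\zeta(s)$ on the line $\beta=1/2$. The zeros are also expected to be simple, and one may ask how often at least one of the two properties holds. We denote the multiplicity of $\rho$ by $m_\rho$. Counting with multiplicity in the range $0<\gamma\le T$, let $N(T)$ be the number of all zeros and $\un(T)$ the number of those that are simple or critical. Then
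\begin{equation*}
 \un(T)=N(T)-B(T),\ \ \text{ where }\ \
 B(T)=\sum_{\substack{\rho\ \mathrm{distinct},\ 0<\gamma\le T\\ \beta\ne1/2,\ m_\rho\ge2}}m_\rho .
\end{equation*}

After the early work of Hardy and Littlewood, Selberg found a positive proportion of the zeros on the critical line (see \cite[Chapter~X]{Tit}). The method of Levinson~\cite{Lev} gave $1/3$, then $2/5$ in the hands of Conrey~\cite{Con}, and eventually $5/12$ (see Pratt, Robles, Zaharescu and Zeindler~\cite{PRZZ}). Farmer~\cite{Far} and Wu~\cite{Wu} applied it to distinct zeros. Under the Riemann hypothesis, a mollified derivative shows that at least $19/27$ of the zeros are simple, by work of Conrey, Ghosh and Gonek~\cite{CGG} and of Bui and Heath-Brown~\cite{BHB}. Xu~\cite{Xu} has recently improved that constant.

The known bounds for $\un(T)$ come from another source, the pair correlation theorem of Montgomery~\cite{Mon}. Its unconditional forms are due to Aryan~\cite{Ary} and to Baluyot, Goldston, Suriajaya and Turnage-Butterbaugh~\cite{BGSTB}. An argument found by Claude and verified by Alp\"oge and Furman~\cite{AF} deduces from it that more than $67.25\%$ of the zeros are both simple and critical. Lamzouri~\cite{Lam} simplified the argument and obtained $\liminf\un(T)/N(T)\ge0.88762\ldots$. Cobeli and Zaharescu~\cite{CZ} reached $0.88893\ldots>8/9$, and Knausg{\aa}rd~\cite{Kna} proved
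\begin{equation*}
 \liminf_{T\to\infty}\frac{\un(T)}{N(T)}\ge0.88931\ldots.
\end{equation*}
By returning to mollifiers, we reduce the exceptional proportion from about $11.07\%$ to less than $1.4\%$.

\begin{theorem}\label{Theorem_main}
Unconditionally,
\begin{equation*}
 \liminf_{T\to\infty}\frac{\un(T)}{N(T)}>0.986 .
\end{equation*}
\end{theorem}

The same proof controls high multiplicities on the critical line.

\begin{theorem}\label{Theorem_four}
Let $B^*(T)$ be the sum of $B(T)$ and the number of critical zeros with $0<\gamma\le T$ and $m_\rho\ge4$, counted with multiplicity. Unconditionally,
\begin{equation*}
 \limsup_{T\to\infty}\frac{B^*(T)}{N(T)}<0.0144 .
\end{equation*}
In particular, more than $98.56\%$ of the zeros have multiplicity at most three.
\end{theorem}

The constants actually obtained are in~\eqref{eq_final}. Xu~\cite[Section~1.2]{Xu} mentions that a proof of the Riemann hypothesis has been announced by Alp\"oge. We have not seen that proof, and nothing here depends on it. The hypothesis gives $B(T)=0$, but it does not make Theorem~\ref{Theorem_four} trivial. Assuming it, Gon\c{c}alves, de Laat and Leijenhorst~\cite{GLL} obtained $97.87\%$ for multiplicity at most three.

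\section{The Levinson--Conrey mean value in brief}\label{Section_Conrey}
In Levinson's method, a combination of $\zeta$ and its derivatives is mollified, and its zeros are counted through its mean square. Wu~\cite{Wu} detects multiple zeros in this way with a function $\zeta M_1+\zeta'M_2$, in which the two mollifiers differ. We also give each derivative its own mollifier, but we count the zeros differently.

Throughout the paper,
\begin{equation*}
 \theta=0.571<\tfrac47,\qquad X=1+2\theta,\qquad \lambda=\tfrac12\log T,\qquad
 s=s_\tau=\frac12+\frac{i\tau}{\lambda},\qquad \cN=\frac{\lambda T}{\pi}.
\end{equation*}
Thus $N(2T)-N(T)\sim\cN$. Let $\Delta=T^{1-\varepsilon_0}$, with $\varepsilon_0>0$ fixed and sufficiently small. For $T\le t_0\le2T$ put
\begin{equation*}
 \psi(\tau)=\exp\Big(-\frac{(\tau/\lambda-t_0)^2}{2\Delta^2}\Big)\ \ \text{ and }\ \
 \langle F\rangle=\frac1{\lambda\Delta\sqrt\pi}\int_\RR\psi(\tau)^2F(\tau)\dd\tau .
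\end{equation*}
Let $Q_1,Q_2$ be fixed polynomials vanishing at $0$, and let
\begin{equation*}
 M_j(s)=\sum_{n\le T^\theta}\frac{\mu(n)}{n^s}\,Q_j\Big(1-\frac{\log n}{\theta\log T}\Big).
\end{equation*}
Conrey's mean value theorem (\cite[Lemma~2 and p.~11]{Con}, see also \cite[Section~2]{Wu}) states that, uniformly in $t_0$ and in bounded complex $a_1,a_2$,
\begin{multline}\label{eq_Conrey}
 \Big\langle\zeta\Big(s+\frac{a_1}{\log T}\Big)\zeta\Big(1-s+\frac{a_2}{\log T}\Big)M_1(s)M_2(1-s)\Big\rangle
 =Q_1(1)Q_2(1)\\
 +\frac1\theta\int_0^1e^{-(a_1+a_2)v}\dd v\int_0^1(Q_1'-a_1\theta Q_1)(Q_2'-a_2\theta Q_2)\dd u+o(1).
\end{multline}
The corresponding first moment is
\begin{equation}\label{eq_first}
 \big\langle\zeta(s+a_1/\log T)M_1(s)\big\rangle=Q_1(1)+o(1).
\end{equation}
Indeed, write $\psi^2=\exp((s-1/2-it_0)^2/\Delta^2)$ and move the line of integration to $\re s=2$. The pole is negligible, and the $n$th term of the Dirichlet series acquires the factor $\exp(-\Delta^2\log^2n/4)$.

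We put these formulas in a more convenient form. For a polynomial $\phi$ with $\phi(X)=0$, a complex number $z$ and an integer $k\ge0$, let
\begin{equation*}
 V\big[(x-1)^ke^{z(x-1)}\phi(y)\big]
 =\lambda^{-k}\zeta^{(k)}\Big(s+\frac z\lambda\Big)\sum_{n\le T^\theta}\frac{\mu(n)}{n^s}\,\phi\Big(1+\frac{\log n}\lambda\Big).
\end{equation*}
Extend $V$ linearly to finite sums $\Phi(x,y)$ of such functions, and set
\begin{equation*}
 U[\Phi]=\Phi(1,1)-V[\Phi]\ \ \text{ and }\ \ \nabla=\partial_x+\partial_y .
\end{equation*}
With $a_j=2z_j$ and $Q_j(u)=\phi_j(X-2\theta u)$, the integral term in~\eqref{eq_Conrey} becomes
\begin{equation*}
 \int_{-1}^1e^{(z_1+z_2)(x-1)}\dd x\int_1^X(\phi_1'+z_1\phi_1)(\phi_2'+z_2\phi_2)\dd y .
\end{equation*}
Cauchy's formula allows us to differentiate \eqref{eq_Conrey} and~\eqref{eq_first} in the shifts. Hence
\begin{equation}\label{eq_isometry}
 \big\langle U[\Phi_1]\,\overline{U[\Phi_2]}\big\rangle
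 =\int_1^X\!\!\int_{-1}^1\nabla\Phi_1\,\overline{\nabla\Phi_2}\dd x\dd y+o(1),
\end{equation}
uniformly in $t_0$ and for bounded exponents, degrees, coefficients and numbers of terms. Directly from the definitions,
\begin{equation}\label{eq_derivative}
 i\partial_\tau U[\Phi]=U[(y-x)\Phi]\ \ \text{ and }\ \ \nabla\big((y-x)\Phi\big)=(y-x)\nabla\Phi .
\end{equation}

\section{The steps leading past 98.6 percent}\label{Section_ideas}
Besides~\eqref{eq_Conrey}, we need only classical zero-counting estimates, which are recalled in Section~\ref{Section_completion}. Fix
\begin{equation*}
 c=X-0.4=1.742,\qquad d=\frac{\pi}{2c}=0.90172\ldots,\qquad h=\frac d2 .
\end{equation*}
Let $g(y)=1+2(y-c)$ for $|y-c|\le0.4$, and $g(y)=0$ otherwise. Then $g\ge0$. We write
\begin{equation*}
 \ell(p)=\int_1^Xg(y)p(y)\dd y,\qquad \ell_n=\ell(x^n),\qquad D=\frac{\mathrm d}{\mathrm dx},\qquad t_+=\max(t,0).
\end{equation*}
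The argument has three parts.

\medskip\noindent\texttt{(A)}
From mollified derivatives of $\zeta$ we build a linear functional $\Lambda_\tau$ whose mean square at $p$ tends to $\int g^2\cdot\int_{-1}^1|p|^2$. If $\zeta(s_\tau+z/\lambda)$ vanishes at $z_1,\dots,z_m$, repetitions indicating multiplicity, then
\begin{equation}\label{eq_identity}
 \Lambda_\tau(p)=\ell(p)\ \ \text{ whenever }\ \ (D-z_1)\cdots(D-z_m)p=0 .
\end{equation}
A solution $p$ that is small on $[-1,1]$ and large on $[1,X]$ thus forces an atypical value of $\Lambda_\tau(p)$.

\medskip\noindent\texttt{(B)}
The value forced in~\eqref{eq_identity} has a known sign. We exploit this through a one-sided large sieve inequality for $\delta$-separated points, in which the mean square is replaced by
\begin{equation}\label{eq_J}
 J_\delta(p)=\frac1\delta\int_{c-0.4}^{c+0.4}\!\int_{-1}^1\frac{|p(x)|^2g(y)^2}{\sin(\delta(y-x))}\dd x\dd y
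 \qquad(0<\delta\le d).
\end{equation}
Note that $0<\delta(y-x)<\pi$ on the domain of integration.

\medskip\noindent\texttt{(C)}
A multiple zero off the line and its reflection give the equation $(D^2-b^2)^2p=0$ with $b>0$. For every $b$, this equation has a solution that is a nonnegative combination of the Legendre polynomials $P_3,P_5,P_7,\dots$. Consequently one cubic accounts for almost the whole bound, whatever the distance from the line. Several such zeros with nearby ordinates are handled by divided differences.

\section{A one-sided large sieve inequality}\label{Section_sieve}
We begin with part~\texttt{(A)}. Let $G(z)=\ell(e^{zx})$.

\begin{lemma}\label{Lemma_W}
There are functions $W_\tau(z)$, depending on $T$, such that $G(z)-W_\tau(z)$ is the product of $\zeta(s_\tau+z/\lambda)$ and a polynomial in $z$, and such that the following holds. For fixed integers $k,l\ge0$ and fixed $r>0$, uniformly in $|z|,|w|\le r$ and in $t_0$,
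\begin{equation}\label{eq_W}
 \big\langle(i\partial_\tau)^kW_\tau(z)\,\overline{(i\partial_\tau)^lW_\tau(w)}\big\rangle
 \longrightarrow\int_1^X\!\!\int_{-1}^1(y-x)^{k+l}e^{(z+\bar w)x}g(y)^2\dd x\dd y
\end{equation}
as $T\to\infty$. Moreover, $\partial_\tau^kW_\tau(z)\ll_{k,r}(T+|\tau|)^2$ for large $T$.
\end{lemma}
\begin{proof}
Choose polynomials $g_j\to g$ in $L^2[1,X]$, and let $e_j$ be the Taylor polynomial of degree $j$ of the exponential function. Then
\begin{equation*}
 \phi_{j,z}(y)=\int_y^Xg_j(v)\,e_j\big(z(v-y+1)\big)\dd v
\end{equation*}
is a polynomial in $y$ and $z$ that vanishes at $y=X$, and
\begin{equation*}
 \phi_{j,z}'(y)+z\phi_{j,z}(y)=-e_j(z)g_j(y)+z\int_y^Xg_j(v)\frac{(z(v-y+1))^j}{j!}\dd v .
\end{equation*}
Put $\Phi_{j,z}=e^{z(x-1)}\phi_{j,z}(y)$. As $j\to\infty$, uniformly for bounded $z$, we have $\Phi_{j,z}(1,1)\to G(z)$ and $\nabla\Phi_{j,z}\to-e^{zx}g(y)$ in $L^2([-1,1]\times[1,X])$. Define
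\begin{equation*}
 W_\tau(z)=G(z)-V[\Phi_{j,z}]=U[\Phi_{j,z}]+\big(G(z)-\Phi_{j,z}(1,1)\big).
\end{equation*}
By \eqref{eq_isometry} and~\eqref{eq_derivative}, the largest difference between the two sides of~\eqref{eq_W} tends to zero if we take first the upper limit in $T$ and then the limit in $j$. It is enough to consider the countably many triples $(k,l,r)$ of integers. Therefore~\eqref{eq_W} holds if $j=j(T)$ tends to infinity slowly enough. For such a choice, the last assertion follows from trivial bounds for $\zeta^{(k)}$ and for the sum over $n$.
\end{proof}

From now on $R\ge8$ is fixed and $r=R+2$. Let $\cB$ be the Banach space of entire functions $p$ with $\|p\|=\sum_{k\ge0}|p^{(k)}(0)|r^{-k}<\infty$. The operator $D$ and the functional $\ell$ are bounded on $\cB$, and $z\mapsto e^{zx}$ is a holomorphic map from the disk $|z|<r$ to $\cB$. For large $T$ define
\begin{equation*}
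 \Lambda_\tau(p)=\sum_{k\ge0}\frac{p^{(k)}(0)}{k!}W_\tau^{(k)}(0),
\end{equation*}
where $W_\tau$ is differentiated in $z$. Cauchy's estimate gives
\begin{equation}\label{eq_norm}
 |\Lambda_\tau(p)|^2\le\|p\|^2\cdot\frac1{2\pi}\int_0^{2\pi}|W_\tau(re^{i\vartheta})|^2\dd\vartheta .
\end{equation}
For $|z|<r$ we have $\Lambda_\tau(x^ke^{zx})=W_\tau^{(k)}(z)$ and $\ell(x^ke^{zx})=G^{(k)}(z)$. By Lemma~\ref{Lemma_W}, these agree if $s_\tau+z/\lambda$ is a zero of multiplicity greater than $k$. This proves~\eqref{eq_identity} when all $|z_i|<r$.

We turn to part~\texttt{(B)}. For $0<\delta\le d$, define the \emph{cost} of a bounded set $\cK\subset\cB$ by
\begin{equation}\label{eq_cost}
 \cJ_\delta(\cK)=\limsup_{T\to\infty}\ \sup_{\cT}\ \frac1\cN\sum_{\tau\in\cT}\sup_{p\in\cK}\big(\re\Lambda_\tau(p)\big)_+^2 .
\end{equation}
Here $\cT$ runs over the subsets of $[\lambda T+T,\,2\lambda T-T]$ whose points are at least $\delta$ apart. The next proof combines the duality argument of Hal\'asz and Montgomery with a kernel that is eventually nonpositive, as in the bounds of Delsarte and of Cohn and Elkies~\cite{CE}. The kernel is Logan's extremal function~\cite{Log}.

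\begin{lemma}\label{Lemma_sieve}
Every polynomial $p$ satisfies $\cJ_\delta(\{p\})\le J_\delta(p)$.
\end{lemma}
\begin{proof}
Write $f(\tau)=\psi(\tau)\Lambda_\tau(p)=\int\widehat f(\xi)e^{-i\xi\tau}\dd\xi$, and consider the measure
\begin{equation*}
 \dd\nu_T=\frac{2\pi}{\lambda\Delta\sqrt\pi}\,|\widehat f(\xi)|^2\dd\xi .
\end{equation*}
By Plancherel's theorem, its $k$th moment is $(\lambda\Delta\sqrt\pi)^{-1}\int\bar f\,(i\partial_\tau)^kf$. Derivatives falling on $\psi$ contribute $o(1)$. Indeed, they are $o(\psi)$ for $|\tau/\lambda-t_0|\le\Delta\log T$, and the remaining range is negligible by the last assertion of Lemma~\ref{Lemma_W}. Differentiating~\eqref{eq_W} in $z$ and $\bar w$ at the origin, we see that the moments of $\nu_T$ converge to those of $\nu$, the image of $|p(x)|^2g(y)^2\dd x\dd y$ under $(x,y)\mapsto y-x$. Since $\nu$ has compact support, the method of moments gives $\int F\dd\nu_T\to\int F\dd\nu$ for every continuous $F$ of polynomial growth. This holds for every choice of $t_0=t_0(T)$, and hence uniformly in $t_0$.

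For $\varepsilon>0$ let
\begin{equation*}
 \omega(\xi)=\sin(\delta\xi)\mathbf 1_{[0,\pi/\delta]}(\xi)+\frac{\varepsilon}{1+\xi^2}.
\end{equation*}
Then $F=1/\omega$ is admissible, $\int\omega^{-1}\dd\nu\le\delta J_\delta(p)$, and
\begin{equation*}
 \int_\RR\omega(\xi)\cos(u\xi)\dd\xi=\frac{\delta\,(1+\cos(\pi u/\delta))}{\delta^2-u^2}+\pi\varepsilon e^{-|u|}.
\end{equation*}
The fraction equals $2/\delta$ at $u=0$ and is nonpositive for $|u|\ge\delta$. Put $a_\tau=(\re f(\tau))_+$ and $S=\sum_{\tau\in\cT}a_\tau^2$. Because the $a_\tau$ are nonnegative,
\begin{equation*}
 \int_\RR\omega(\xi)\Big|\sum_{\tau\in\cT}a_\tau e^{-i\xi\tau}\Big|^2\dd\xi\le\Big(\frac2\delta+O_\delta(\varepsilon)\Big)S .
\end{equation*}
On the other hand, $S=\re\int\widehat f(\xi)\sum a_\tau e^{-i\xi\tau}\dd\xi$. The Cauchy--Schwarz inequality yields $S\le(2/\delta+O_\delta(\varepsilon))\int|\widehat f|^2/\omega$. As $\varepsilon$ is arbitrary,
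\begin{equation*}
 \sum_{\tau\in\cT}\psi(\tau)^2\big(\re\Lambda_\tau(p)\big)_+^2\le\big(J_\delta(p)+o(1)\big)\frac{\lambda\Delta\sqrt\pi}{\pi},
\end{equation*}
uniformly in $\cT$ and $t_0$. We finish by integrating over $T\le t_0\le2T$, since $\int_T^{2T}\psi(\tau)^2\dd t_0\sim\Delta\sqrt\pi$ uniformly for $\tau\in\cT$.
\end{proof}

\begin{lemma}\label{Lemma_cost}
The cost has the following properties.
\begin{enumerate}
\item[(a)] $\cJ_\delta(\cK+\cK')^{1/2}\le\cJ_\delta(\cK)^{1/2}+\cJ_\delta(\cK')^{1/2}$.
\item[(b)] $\cJ_\delta(\cK)\ll_{r,\delta}\sup_{p\in\cK}\|p\|^2$.
\item[(c)] If $\cK$ is compact and lies in the closed convex hull of $\{0\}\cup\cK_1\cup\cK_2\cup\cdots$, then $\cJ_\delta(\cK)\le\sum_n\cJ_\delta(\cK_n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is Minkowski's inequality. For (b), apply the Sobolev--Gallagher inequality
\begin{equation*}
 |F(\tau)|^2\ll_\delta\int_{\tau-\delta/2}^{\tau+\delta/2}\big(|F|^2+|F'|^2\big)
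\end{equation*}
to $F(\tau)=W_\tau(z)$. Together with~\eqref{eq_W}, integrated over $t_0$, it gives $\sum_{\tau\in\cT}|W_\tau(z)|^2\ll_{r,\delta}\cN$ for $|z|=r$. Now use~\eqref{eq_norm}.

For (c), let $\mathcal H_k$ be the convex hull of $\{0\}\cup\cK_1\cup\dots\cup\cK_k$. A real linear functional has the same supremum on a set as on its convex hull, so $\cJ_\delta(\mathcal H_k)\le\sum_{n\le k}\cJ_\delta(\cK_n)$. The open $\varepsilon$-neighborhoods of the $\mathcal H_k$ increase and cover $\cK$, so one of them contains $\cK$. Apply (a) and (b), and let $\varepsilon\to0$.
\end{proof}

\section{Explicit test functions and their cost}\label{Section_tests}
\subsection{Selection of the polynomials and numerical bounds}
Let $P_n$ be the Legendre polynomial with $P_n(1)=1$, and put
\begin{equation*}
 p_n=P_n+\tfrac1{20}P_n' .
\end{equation*}
Since $P_n>0$ and $P_n'\ge0$ on $[1,\infty)$, we have $\ell(p_n)\ge\ell(P_n)>0$. We also set
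\begin{equation*}
 C_7=1.024,\quad L_7=0.948\,\ell_7,\qquad\text{and}\qquad C_n=3.11,\quad L_n=0.568\,\ell_n\quad(n\ge9).
\end{equation*}

\begin{lemma}\label{Lemma_numbers}
With both sums taken over odd $n$,
\begin{align*}
 \frac{J_d(p_3)}{\ell(p_3)^2}&<0.00319, & \sum_{n\ge5}\frac{J_d(p_n)}{\ell(p_n)^2}&<0.000035,\\
 \frac{J_d(P_4)}{\ell(P_4)^2}&<0.0004, & \sum_{n\ge7}\frac{(n-2)C_nJ_h(x^n)}{L_n^2}&<0.00096 .
\end{align*}
\end{lemma}
\begin{proof}
The elementary integrals used below are listed in Appendix~\ref{Appendix}. In~\eqref{eq_J} we have $\sin(d(y-x))=\cos(dw)$, where $w=y-c-x$ and $|w|\le1.4$. The Taylor coefficients of the secant are nonnegative. Hence $\sec(dw)-1-d^2w^2/2-5d^4w^4/24$, divided by $w^6$, is largest at $|w|=1.4$. As $\sec(1.4d)<3.2947$, we get
\begin{equation}\label{eq_secant}
 \sec(dw)\le1+0.4066\,w^2+0.1378\,w^4+0.1287\,w^6\qquad(|w|\le1.4).
\end{equation}
For $q=\frac25p_3=x^3+0.15x^2-0.6x-0.03$, this gives $J_d(q)<1.6\cdot0.04039/d$, while $\ell(q)>4.7407$. The bound for $p_3$ follows.

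For the other bounds, write $J_\delta(p)=\int_{-1}^1|p|^2\kappa_\delta$, where
\begin{equation*}
 \kappa_\delta(x)=\frac1\delta\int_{c-0.4}^{c+0.4}\frac{g(y)^2}{\sin(\delta(y-x))}\dd y
\end{equation*}
is convex on $[-1,1]$. From~\eqref{eq_secant} we find $\kappa_d(1)<1.56$ and $\kappa_d(-1)<2.5$, so $\kappa_d(x)\le2.03-0.47x$. Now
\begin{equation*}
 \int_{-1}^1p_n^2=\frac2{2n+1}+\frac{n(n+1)}{400}\ \ \text{ and }\ \ \int_{-1}^1xp_n^2=\frac{n}{5(2n+1)}\ge0 .
\end{equation*}
Thus $J_d(p_n)\le2.03\int p_n^2$, and likewise $J_d(P_4)\le2.03\cdot2/9$. The bound for $P_4$ follows from $\ell(P_4)>33.7$.

Since $\ell(p_5)>125$, the term $n=5$ of the first sum is less than $3.34\cdot10^{-5}$. For $n\ge7$ we bound the term by $2.03\,\ell(P_n)^{-2}\int p_n^2$, which is less than $4\cdot10^{-7}$ at $n=7$ because $\ell(P_7)>1233$. The identity $(n+1)(P_{n+1}-yP_n)=(y^2-1)P_n'$ shows that $\ell(P_{n+2})\ge1.8\,\ell(P_n)$. Also $\int p_{n+2}^2\le1.61\int p_n^2$ for $n\ge7$. So each of these bounds is less than half of the preceding one, and the first sum is less than $3.42\cdot10^{-5}$.

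On the support of $g$ we have $\sin(h(y-1))\ge0.9558\,h(y-1)$ and $\sin(h(y+1))\ge0.87$. Therefore $\kappa_h(1)<5.704$ and $\kappa_h(-1)<2.476$, and convexity gives $J_h(x^n)\le8.18/(2n+1)$. With $\ell_7>73.47$ and $\ell_9>286.8$, the resulting bounds for the terms $n=7$ and $n=9$ of the second sum are below $0.000576$ and $0.000354$. By the Cauchy--Schwarz inequality, $\ell_{n+2}/\ell_n\ge\ell_9/\ell_7>3.9$ for odd $n\ge7$. From $n=9$ onward, consecutive bounds thus have ratio at most $1.07/3.9^2<1/14$. The second sum is less than $0.000576+\frac{14}{13}\cdot0.000354<0.00096$.
\end{proof}

\subsection{A multiple zero and its reflection}
The next lemma carries out the first half of part~\texttt{(C)}. It rests on a case of the total positivity of Bessel functions, which we prove directly.

\begin{lemma}\label{Lemma_pair}
For $k=2,3$ there is a compact set $\cK^{(k)}\subset\cB$ that contains, for every $b\in[0,R]$, a solution of $(D^2-b^2)^kp=0$ with $\ell(p)=1$. These sets satisfy
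\begin{equation*}
 \cJ_d(\cK^{(2)})<0.003225\ \ \text{ and }\ \ \cJ_d(\cK^{(3)})<0.000035 .
\end{equation*}
\end{lemma}
\begin{proof}
Rodrigues' formula gives
\begin{equation*}
 \sinh(bx)=\sum_{n\ \mathrm{odd}}(2n+1)i_n(b)P_n(x),\qquad
 i_n(b)=\frac{b^n}{2^{n+1}n!}\int_{-1}^1e^{bt}(1-t^2)^n\dd t .
\end{equation*}
Here $|i_n(b)|\le e^{|b|}|b|^n/(2n+1)!!$. From $|P_n^{(n-2j)}(0)|=(2n-2j-1)!!/(2^jj!)$ we get $\|P_n\|\ll_r(2n-1)!!\,r^{-n}$. So the series converges in $\cB$, locally uniformly for complex $|b|<r$, and it may be differentiated termwise in $b$.

The modified spherical Bessel function $i_n$ is positive for $b>0$ and satisfies $(b^2i_n')'=(b^2+n(n+1))i_n$. It follows that
\begin{equation}\label{eq_Wronskian}
 b^2\,i_m^2\Big(\frac{i_n}{i_m}\Big)'=\big(n(n+1)-m(m+1)\big)\int_0^bi_mi_n>0\qquad(n>m,\ b>0).
\end{equation}
Let $u_{1,b}=\sinh(bx)/(3i_1(b))$, whose coefficient of $P_1$ is $1$. For $k=1,2$, let $u_{k+1,b}$ be $\partial_bu_{k,b}$ divided by its coefficient of $P_{2k+1}$. By~\eqref{eq_Wronskian} with $m=1$, the function $u_{2,b}$ is well defined for $b>0$, and its coefficient of $P_n$, for odd $n\ge3$, is a positive constant times
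\begin{equation*}
 \int_0^bi_1i_n\Big/\int_0^bi_1i_3 .
\end{equation*}
The derivative of this ratio has the sign of $\int_0^bi_1(t)\big(i_n(b)i_3(t)-i_3(b)i_n(t)\big)\dd t$. For $n>3$ this is positive, by~\eqref{eq_Wronskian} with $m=3$. Hence $u_{3,b}$ is also well defined, and
\begin{equation}\label{eq_positive}
 u_{k,b}=P_{2k-1}+\sum_{n>2k-1,\ n\ \mathrm{odd}}c_{k,n}(b)P_n,\qquad c_{k,n}(b)\ge0 .
\end{equation}
As a combination of the functions $\partial_b^j\sinh(bx)$ with $j<k$, the function $u_{k,b}$ is annihilated by $(D^2-b^2)^k$.

Near $b=0$, induction on $k$ shows that $u_{k,b}$ is an even holomorphic function of $b$, and that $c_{k,n}$ vanishes to order exactly $n-2k+1$. Indeed, each step divides an odd holomorphic function by an odd scalar function with a simple zero. Thus $b\mapsto u_{k,b}$ is continuous on $[0,R]$, and $u_{k,0}=P_{2k-1}$ is annihilated by $D^{2k}$.

Let $\cK^{(k)}$ consist of the functions $v/\ell(v)$, where $v=(1+D/20)u_{k,b}$ and $0\le b\le R$. This set is compact. By~\eqref{eq_positive}, it lies in the closed convex hull of the polynomials $p_n/\ell(p_n)$ with odd $n\ge2k-1$. Lemmas~\ref{Lemma_sieve}, \ref{Lemma_cost}(c) and~\ref{Lemma_numbers} give the stated costs.
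\end{proof}

\subsection{Zeros with nearby ordinates}
Call a multiset $\{z_1,\dots,z_m\}$ a \emph{cluster} if it satisfies the following conditions:
\begin{itemize}
\item $m$ is even and $8\le m\le R$;
\item it is invariant under $z\mapsto-\bar z$, and $|\re z_j|\le R$, $|\im z_j|\le h$ for all $j$;
\item if $m=8$, then for some $\sigma_0\ge0$ four of the imaginary parts equal $\sigma_0$ and the other four equal $-\sigma_0$.
\end{itemize}

\begin{lemma}\label{Lemma_cluster}
There is a compact set $\cK^*\subset\cB$ with $\cJ_h(\cK^*)<0.00096$ that contains, for every cluster, a solution of $(D-z_1)\cdots(D-z_m)p=0$ with $\re\ell(p)\ge\sqrt{m-3}$.
\end{lemma}
\begin{proof}
For odd $n\ge7$, let $\cA_n$ be the set of functions $x^n\EE e^{i\sigma x}$, where $\sigma$ is a real random variable with $|\sigma|\le h$. For $n=7$ we require in addition that $\sigma$ be symmetric and that $\EE\sigma^2\le h^2/9$. We claim that
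\begin{equation}\label{eq_An}
 \re\ell(f)\ge L_n\ \ (f\in\cA_n)\ \ \text{ and }\ \ \cJ_h(\cA_n)\le C_nJ_h(x^n).
\end{equation}
The first inequality holds because $hX<\pi/2$, $\cos(hX)>0.568$ and $1-h^2X^2/18>0.948$. For the second, expand
\begin{equation*}
 x^n\EE e^{i\sigma x}=\sum_{k\ge0}\EE\big((\sigma/h)^k\big)\,\frac{(ih)^k}{k!}x^{n+k},
\end{equation*}
which converges in $\cB$ uniformly on $\cA_n$. The expectation lies in $[0,1]$ for even $k$ and in $[-1,1]$ for odd $k$. Since $J_h(x^{n+k})\le J_h(x^n)$, Lemma~\ref{Lemma_sieve} bounds the cost of the $k$th terms by $(h^k/k!)^2J_h(x^n)$ for even $k$, and by twice this for odd $k$. Lemma~\ref{Lemma_cost}(a),(b) then gives the claim with the constant $(\cosh h+\sqrt2\sinh h)^2<3.11$. For $n=7$ the odd terms vanish, and the expectation is at most $1/9$ for even $k\ge2$. The constant becomes $(1+(\cosh h-1)/9)^2<1.024$. This proves~\eqref{eq_An}.

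Given a cluster, let $v(x)$ be $(m-1)!$ times the divided difference of $z\mapsto e^{zx}$ at $z_1,\dots,z_m$. It solves the differential equation. Let $(u_1,\dots,u_m)$ be uniformly distributed on the simplex $u_j\ge0$, $\sum u_j=1$, and write $\sum u_jz_j=\eta+i\sigma$. The symmetry of the cluster shows that $(\eta,\sigma)$ and $(-\eta,\sigma)$ have the same law. By the Hermite--Genocchi formula,
\begin{equation*}
 v(x)=x^{m-1}\,\EE\big(\cosh(\eta x)e^{i\sigma x}\big)=\sum_{n\ge m-1,\ n\ \mathrm{odd}}a_nf_n(x),\qquad
 a_n=\frac{\EE\,\eta^{n-m+1}}{(n-m+1)!}\ge0 .
\end{equation*}
Here $a_{m-1}=1$, terms with $a_n=0$ are omitted, and $f_n\in\cA_n$ comes from the law of $\sigma$ weighted by $\eta^{n-m+1}$. The index $n=7$ occurs only for $m=8$. In that case $\sigma=\sigma_0(2Y-1)$, where $Y$ has the beta distribution with parameters $(4,4)$. So $\sigma$ is symmetric and $\EE\sigma^2=\sigma_0^2/9$, as required. The series converges in $\cB$ because $|\eta|+|\sigma|\le R+1<r$.

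Put $p=\sqrt{m-3}\,v/\sum_na_nL_n$. Then $\re\ell(p)\ge\sqrt{m-3}$ by~\eqref{eq_An}. For each of the finitely many $m$, the clusters form a compact set on which $p$ depends continuously. So the set $\cK^*$ of all these $p$ is compact. Since $m-3\le n-2$ in every term, $\cK^*$ lies in the closed convex hull of $0$ and the sets $\sqrt{n-2}\,L_n^{-1}\cA_n$. We conclude by Lemma~\ref{Lemma_cost}(c), \eqref{eq_An} and Lemma~\ref{Lemma_numbers}.
\end{proof}

\section{Two classical estimates and completion of the proof}\label{Section_completion}
Selberg's density theorem \cite[Theorem~9.19(C)]{Tit} states that the number of zeros with $\beta>\alpha$ and $0<\gamma\le T$ is
\begin{equation}\label{eq_Selberg}
 \ll T^{1-(\alpha-1/2)/4}\log T,\ \ \text{ uniformly for }\ 1/2\le\alpha\le1 .
\end{equation}
Fujii's mean square estimate for the increments of $S(t)$ \cite[Section~9.25]{Tit}, combined with the Riemann--von Mangoldt formula, gives
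\begin{equation}\label{eq_Fujii}
 \int_T^{2T}\big(N(t+2/\lambda)-N(t)\big)^2\dd t\ll T .
\end{equation}
Both results are unconditional.

For Theorem~\ref{Theorem_main}, a \emph{block} is a pair $\{\rho,1-\bar\rho\}$ with $\beta\ne1/2$, $m_\rho\ge2$ and $T<\gamma\le2T$. Its mass is $2m_\rho$. For Theorem~\ref{Theorem_four}, a critical zero in this range with $m_\rho\ge4$ is also a block, of mass $m_\rho$. Every block has mass at least $4$. We call $\lambda\gamma$ its \emph{position} and $b=\lambda|\beta-1/2|$ its \emph{width}.

Discard the blocks of width greater than $R$, and those with position outside $[\lambda T+T,\,2\lambda T-T]$. By~\eqref{eq_Selberg} and the Riemann--von Mangoldt formula, their total mass is $O(e^{-R/2}\cN+T)$.

Let $\tau_1$ be the least remaining position, and collect into a first group all blocks with position in $[\tau_1,\tau_1+d)$. Repeat with the blocks that are left. This produces $d$-separated points $\tau_1<\tau_2<\cdots$ and groups of masses $m_1,m_2,\dots$. We have $m_j\le N(t+2/\lambda)-N(t)$ whenever $\lambda t\in[\tau_j-d,\tau_j)$, and these intervals are disjoint. So~\eqref{eq_Fujii} gives $\sum m_j^2\ll\cN$, and the groups with $m_j>R$ have total mass $O(\cN/R)$, with an absolute constant. We discard them too. For the remaining groups,
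\begin{equation}\label{eq_split}
 \sum_jm_j\le4\,\#\{j\}+\#\{j:m_j=5\}+3\,\#\{j:m_j\in\{6,7\}\}+\sum_{m_j\ge8}(m_j-4).
\end{equation}
We estimate the four terms in turn.

\smallskip
\emph{All groups.} There is a block at position $\tau_j$, say of width $b$, so $\zeta(s_{\tau_j}+z/\lambda)$ is divisible by $(z^2-b^2)^2$. By~\eqref{eq_identity} and Lemma~\ref{Lemma_pair}, some $p\in\cK^{(2)}$ satisfies $\Lambda_{\tau_j}(p)=1$. By~\eqref{eq_cost}, there are at most $0.003225\,\cN$ groups when $T$ is large.

\smallskip
\emph{Mass five.} Such a group is a single critical zero of multiplicity five, so it occurs only for Theorem~\ref{Theorem_four}. Here $\Lambda_{\tau_j}(P_4)=\ell(P_4)$. By Lemmas~\ref{Lemma_sieve} and~\ref{Lemma_numbers}, there are at most $0.0004\,\cN$ such groups.

\smallskip
\emph{Mass six or seven.} The group is again a single block, and $\zeta(s_{\tau_j}+z/\lambda)$ is divisible by $(z^2-b^2)^3$. Using $\cK^{(3)}$, we find at most $0.000035\,\cN$ such groups.

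\smallskip
\emph{Mass at least eight.} Let $\tau_j'$ be the midpoint of the least and greatest positions in the group. Since $\tau_j\le\tau_j'<\tau_j+h$, these points are $h$-separated. Write the zeros of the group, with multiplicity, as $s_{\tau_j'}+z_i/\lambda$. If $m_j$ is odd, omit one copy of a critical zero of odd multiplicity. There remains an even number $m\ge m_j-1$ of points $z_i$, invariant under $z\mapsto-\bar z$. If $m=8$, they come from one block, or from two blocks that contribute four points each. In all cases they form a cluster. By~\eqref{eq_identity} and Lemma~\ref{Lemma_cluster}, some $p\in\cK^*$ satisfies
\begin{equation*}
 \big(\re\Lambda_{\tau_j'}(p)\big)_+^2\ge m-3\ge m_j-4 .
\end{equation*}
Thus the last sum in~\eqref{eq_split} is at most $0.00096\,\cN$ for large $T$.

\smallskip
We have $4\cdot0.003225+3\cdot0.000035+0.00096=0.013965$. Letting first $T\to\infty$ and then $R\to\infty$, we obtain $B(2T)-B(T)\le(0.013965+o(1))\cN$. The same holds for $B^*$ with $0.0004$ added to the constant. Since $\cN\sim N(2T)-N(T)$, summation over dyadic ranges gives
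\begin{equation}\label{eq_final}
 \limsup_{T\to\infty}\frac{B(T)}{N(T)}\le0.013965\ \ \text{ and }\ \
 \limsup_{T\to\infty}\frac{B^*(T)}{N(T)}\le0.014365 .
\end{equation}
This proves Theorems~\ref{Theorem_main} and~\ref{Theorem_four}.\qed

\begin{remark}
We have not proved the expected relation $\un(T)\sim N(T)$. Our test functions do not distinguish a pair of double zeros very close to the line from a critical zero of multiplicity four. To reach proportion one in this way, one would have to show that such critical zeros have density zero as well. As far as we know, this is open even under the Riemann hypothesis.
\end{remark}

\appendix
\section{The integrals behind the numerical bounds}\label{Appendix}
\noindent\texttt{Step 1.}
Let $\alpha_k=\frac12\int_{-1}^1x^kq(x)^2\dd x$ and $\nu_k=\frac1{0.8}\int_{-0.4}^{0.4}v^k(1+2v)^2\dd v$, where
\begin{equation*}
 q(x)^2=x^6+0.3x^5-1.1775x^4-0.24x^3+0.351x^2+0.036x+0.0009 .
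\end{equation*}
These rational numbers, rounded to seven decimals, are as follows.
\begin{center}\small
\begin{tabular}{@{}cccccccc@{}}
\toprule
$k$&0&1&2&3&4&5&6\\
\midrule
$\alpha_k$&0.0252571&0.0068571&0.0133968&0.0062476&0.0103986&0.0057489&0.0090062\\
$\nu_k$&1.2133333&0.2133333&0.0738133&0.0204800&0.0074606&0.0023406&0.0008764\\
\bottomrule
\end{tabular}
\end{center}

\medskip\noindent\texttt{Step 2.}
The integral of $w^kq(x)^2g(y)^2$ over the rectangle in~\eqref{eq_J} is $1.6\,I_k$, where $I_k=\sum_j\binom kj(-1)^j\alpha_j\nu_{k-j}$. The table gives
\begin{equation*}
 I_0<0.030646,\qquad I_2<0.015194,\qquad I_4<0.012846,\qquad I_6<0.013950 .
\end{equation*}
Hence $I_0+0.4066I_2+0.1378I_4+0.1287I_6<0.04039$. Replacing $\alpha_j$ by $1$ and by $(-1)^j$ in the same calculation gives $d\,\kappa_d(1)<0.8\cdot1.7576$ and $d\,\kappa_d(-1)<0.8\cdot2.8008$.

\medskip\noindent\texttt{Step 3.}
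The bounds for $\kappa_h(\pm1)$ use $\int g^2<0.97067$ and
\begin{equation*}
 \int_{1.342}^{2.142}\frac{g(y)^2}{y-1}\dd y=0.8256+0.484^2\log\frac{1.142}{0.342}<1.1081 .
\end{equation*}

\medskip\noindent\texttt{Step 4.}
The numbers $\ell_k=\int_{1.342}^{2.142}(2y-2.484)y^k\dd y$, rounded to the digits shown, are
\begin{center}\small
\begin{tabular}{@{}ccccccccc@{}}
\toprule
$k$&0&1&2&3&4&5&7&9\\
\midrule
$\ell_k$&0.8&1.47893&2.76762&5.23698&10.0092&19.3027&73.4713&286.885\\
\bottomrule
\end{tabular}
\end{center}
They give $\ell(q)>4.7407$, $\ell(P_4)>33.7$, $\ell(p_5)>125$ and $\ell(P_7)>1233$.

\end{document}
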